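# Likelihood ratio inference for the mode of a bivariate log-concave density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the likelihood ratio test for the location of the mode of a log-concave density on $\mathbb R^2$. Suppose that the log-density is twice continuously differentiable near the mode, with nonsingular Hessian. We prove that the statistic converges in distribution to a random variable $\mathbb D$ whose law is continuous and is the same for all such densities. Inverting the test gives confidence regions with asymptotically exact coverage and diameter of the optimal order $n^{-1/6}$. They need no bandwidth and no estimate of the Hessian. We also find the local limit of the mode-constrained estimator.

We then show that $\mathbb D$ lies below $\chi^2_2$ in the increasing convex order, which yields explicit critical values. In Gaussian convex regression with a symmetric design and regression function, the corresponding bound holds in every dimension and at every sample size.

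## 1. Introduction and overview

A log-concave density is unimodal, and it can be estimated by maximum likelihood without a smoothing parameter. It is natural to ask for a confidence set for its mode that is equally free of tuning.

On the line this has been achieved. Groeneboom, Jongbloed and Wellner (2001) constructed the relevant limit process, and Balabdaoui, Rufibach and Wellner (2009) derived the pointwise limits of the maximum likelihood estimator (MLE). Doss and Wellner (2019a) developed the theory of the MLE with a prescribed mode. In (2019b) they used it to prove a Wilks phenomenon: under a curvature assumption, the likelihood ratio statistic for the mode has a limit free of nuisance parameters. This parallels the result of Banerjee and Wellner (2001) for monotone functions. Deng, Han and Sen (2023) found other univariate pivots.

In higher dimensions, existence and consistency of the MLE are known (Cule, Samworth and Stewart, 2010; Dümbgen, Samworth and Schuhmacher, 2011). So are global rates (Kim and Samworth, 2016; Kur, Dagan and Rakhlin, 2019). We know of no published limit theory for the likelihood ratio. Existing confidence sets for a multivariate mode use a bandwidth (Genovese et al., 2016) or a reduction to one dimension (Paul and Kuchibhotla, 2025).

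There are three obstacles to extending the univariate theory.

- It rests on knots, at which the estimator nearly interpolates the empirical distribution function. No such description is available in the plane.
- The constrained and unconstrained fits may differ everywhere, yet their log-likelihoods must be compared to within $o_p(1)$.
- The mode is one particular point. Results that hold at most points say nothing about it.

Our goals are the following.

(a) Prove the Wilks phenomenon for the mode in the plane.

(b) Identify the joint local limit of the constrained and unconstrained estimators.

(c) Show that the confidence regions have asymptotically exact coverage and the optimal order of size.

(d) Give explicit critical values.

Several ideas are borrowed from other fields. The local rate comes from an improvement of flatness iteration, as in elliptic regularity theory. Translation invariance of the limit comes from a pair of opposite, slowly varying deformations. This is the device of Pfister (1981) for the theorem of Mermin and Wagner (1966), and Richthammer (2007) used it for point configurations. Comparing bulk and boundary energies to prove uniqueness is standard for disordered systems; see Aizenman and Wehr (1990) and Dirr and Orlandi (2011). The chi-square bound uses the waist inequality of Gromov (2003).

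Section 2 gives finite sample identities and Section 3 states the results. Section 4 lists what remains open. Section 5 outlines the proofs, which occupy Sections 6 and 7.

## 2. Maximum likelihood: finite sample properties

### 2.1. Notation and terminology

Let $\mathcal{LC}$ be the class of upper semicontinuous log-concave densities on $\mathbb R^2$, and let $\mathcal{LC}_x$ consist of those that attain their maximum at $x$. The observations $X_1,\dots,X_n$ are i.i.d. with law $P_0$ and density $f_0=e^{\varphi_0}$. Their empirical measure is $\mathbb P_n$.

For $n\ge3$ the MLE $\hat f_n=e^{\hat\varphi_n}$ over $\mathcal{LC}$ exists almost surely. The function $\hat\varphi_n$ is continuous on the convex hull of the data and equals $-\infty$ elsewhere. Put
$$\log\lambda_n(x)=\sum_i\log\hat f_n(X_i)-\sup_{f\in\mathcal{LC}_x}\sum_i\log f(X_i).$$
A *mode-constrained estimator* is any $\hat f_n^0=e^{\hat\varphi_n^0}\in\mathcal{LC}_m$ whose log-likelihood is within $o_p(1)$ of the supremum over $\mathcal{LC}_m$.

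**Curvature Assumption.** We have $f_0\in\mathcal{LC}_m$, the function $\varphi_0$ is finite and $C^2$ near $m$, and $H=-D^2\varphi_0(m)$ is positive definite.

We write $B(y,R)$ for a closed disc, $B_R=B(0,R)$, and $q(y)=|y|^2/2$. The inner product and norm of $L^2(\mathbb R^2)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. Inequalities for Hessians hold in the sense of distributions.

Let $\mathcal K_R$ be the set of functions that vanish outside $B_R$ and are differences of two convex 1-Lipschitz functions. It is compact in the uniform norm. Let $\mathcal T$ be the union of all multiples of the sets $\mathcal K_R$. A family is *bounded in $\mathcal T$* if it lies in one such multiple.

*White noise* $W$ is the centered Gaussian process with covariance $\langle\cdot,\cdot\rangle$. We use the version that is linear on $\mathcal T$ and continuous on each $\mathcal K_R$ (Lemma 7.2). For $\theta\in L^2$, $W+\theta$ denotes $\psi\mapsto W(\psi)+\langle\theta,\psi\rangle$.

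### 2.2. The likelihood in local coordinates

The problem is affine equivariant. In this subsection and in the proofs we therefore take $m=0$ and $H=I$.

Set $h=(nf_0(0))^{-1/6}$ and $Y_i=X_i/h$. To a concave $\varphi$ we associate the convex function
$$G(y)=h^{-2}\{\varphi_0(0)-\varphi(hy)\}.$$
Let $F_n$, $F_n^0$ and $q_n$ correspond to $\hat\varphi_n$, $\hat\varphi_n^0$ and $\varphi_0$. Put $u_n=F_n-q_n$ and $\rho_n=e^{-h^2q_n}$. Then $q_n\to q$ and $\rho_n\to1$ in $C^2$ on compact sets.

Up to a constant, $-\sum_i\varphi(X_i)+n\int e^\varphi$ equals
$$\mathcal L_n(G)=h^2\sum_iG(Y_i)+h^{-4}\int e^{-h^2G}.$$
Define $\mathcal E_n(G)=\mathcal L_n(G)-\mathcal L_n(F_n)$ and
$$W_n(\psi)=h^2\sum_i\psi(Y_i)-h^{-2}\int\psi\rho_n,\qquad \Lambda_n(\psi)=h^2\sum_i\psi(Y_i)-h^{-2}\int\psi e^{-h^2F_n}.$$

**Lemma 2.1.** *Let $G$ be continuous on the convex hull of the $Y_i$.*

*A. We have $\Lambda_n(F_n)=0$. If $G$ is convex, then $\Lambda_n(G)\ge0$.*

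*B. We have $\mathcal E_n(G)=\Lambda_n(G)+\mathcal B_n(G)$, where*
$$\mathcal B_n(G)=h^{-4}\int\{e^{-h^2G}-e^{-h^2F_n}+h^2(G-F_n)e^{-h^2F_n}\}\ge0.$$
*Off the hull the integrand is read as $e^{-h^2G}$.*

*C. We have $\log\lambda_n(x)=\inf\{\mathcal E_n(G):G\text{ closed convex},\ G\ge G(x/h)\}$.*

*Proof.* Minimizing $\mathcal L_n(G+c)$ over constants $c$ normalizes the density. This gives C, and shows that $F_n$ minimizes $\mathcal L_n$ over convex functions. Differentiating along $F_n+tG$ and $(1+t)F_n$ gives A. Part B follows by subtraction. ∎

## 3. Local limit processes and limiting distributions

### 3.1. The limit processes, unconstrained and constrained

Formally, the limit of $F_n$ minimizes $\frac12\|G-q\|^2+W(G)$ over convex $G$. This criterion diverges, so we use its variational inequality.

**Definition.** A *stationary solution* is a pair $(W,U)$, with $W$ white noise and $U$ a random continuous function, satisfying the following conditions.

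(i) $F=q+U$ is convex.

(ii) Almost surely, $\Lambda(\psi):=W(\psi)+\langle U,\psi\rangle\ge0$ for every $\psi\in\mathcal T$ such that $F+\psi$ is convex.

(iii) The law of $(W,U)$ is invariant under simultaneous translations.

(iv) $\sup_{B_1}|U|$ has finite moments of all orders.

Fix a countable $\mathbb Q$-linear space $\Theta$ of smooth, compactly supported functions with integral zero. We take it dense in $L^2$ and invariant under $y\mapsto-y$.

**Theorem 3.1.**

*A. A stationary solution exists. There is a measurable map $\mathcal U$ such that every stationary solution has $U=\mathcal U(W)$ almost surely.*

*B. Put $F=q+\mathcal U(W)$ and $F_\theta=q+\mathcal U(W+\theta)$. Almost surely,*
$$M(\theta)=\lim_{k\to\infty}\frac1k\sum_{j=1}^k\langle\theta,F_{j\theta/k}-F\rangle$$
*exists for all $\theta\in\Theta$. The functional*
$$\mathcal E(G)=\sup_{\theta\in\Theta}\{M(\theta)-\langle\theta,G-F\rangle\}$$
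*has a unique minimizer $F^0$ over*
$$\mathcal M=\{G\text{ finite convex}:G-F\in L^2,\ G\ge G(0)\}.$$

The quantity $\mathcal E(G)$ is the excess of the formal criterion at $G$, defined through a Legendre transform. We set
$$\mathbb D=2\mathcal E(F^0).$$
Nothing in this construction depends on $f_0$.

### 3.2. The likelihood ratio and the estimators

**Theorem 3.2 (Wilks phenomenon for the mode).** *Let the Curvature Assumption hold.*

*A. We have $2\log\lambda_n(m)\to_d\mathbb D$.*

*B. Let $h=\{\sqrt{\det H}/(nf_0(m))\}^{1/6}$. Jointly with A, and uniformly for $y$ in compact sets,*
$$h^{-2}\begin{pmatrix}\varphi_0(m)-\hat\varphi_n(m+hH^{-1/2}y)\\ \varphi_0(m)-\hat\varphi_n^0(m+hH^{-1/2}y)\end{pmatrix}\to_d\begin{pmatrix}F(y)\\F^0(y)\end{pmatrix}.$$

*C. The variable $\mathbb D$ takes values in $(0,\infty)$ and has no atoms. For $\alpha\in(0,1)$, let $P(\mathbb D>d_\alpha)=\alpha$ and*
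$$J_{n,\alpha}=\{x:2\log\lambda_n(x)\le d_\alpha\}.$$
*Then $P(m\in J_{n,\alpha})\to1-\alpha$ and $\sup_{x\in J_{n,\alpha}}|x-m|=O_p(n^{-1/6})$.*

The rate $n^{-1/6}$ is the minimax rate for a bivariate mode under two derivatives. See Tsybakov (1990), and Seregin and Wellner (2010) for local lower bounds under convexity constraints. By part A, $d_\alpha$ can be approximated by simulating from the standard normal distribution.

### 3.3. Comparison with the chi-square distribution

**Theorem 3.3.** *Let $\phi$ be increasing and convex.*

*A. Let $Y_i=g_0(x_i)+\xi_i$, $1\le i\le n$, with $\xi_i$ i.i.d. $N(0,1)$ and $x_i\in\mathbb R^d$. Suppose that $x\mapsto2m-x$ permutes the design and leaves $g_0$ unchanged. Let $T$ be the minimal residual sum of squares over convex functions minimized at $m$, minus that over all convex functions. Then, for all $n$ and $d$,*
$$\mathbb E\phi(T)\le\mathbb E\phi(\chi_d^2).$$

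*B. We have $\mathbb E\phi(\mathbb D)\le\mathbb E\phi(\chi_2^2)$. In particular $\mathbb E\mathbb D\le2$, and*
$$d_\alpha\le2+2\log(1/\alpha).$$

Thus the cutoff $8$ gives asymptotic coverage of at least $95\%$ for every bivariate density satisfying the Curvature Assumption. No symmetry of $f_0$ is needed.

## 4. Outlook and further problems

(a) We do not prove a Wilks theorem for densities in dimension three or more. Proposition 6.5 uses the fact that a disc can be translated by a compactly supported deformation of arbitrarily small Dirichlet energy. This fails in three dimensions.

(b) The coverage in Theorem 3.2 is pointwise in $f_0$. Uniformity, and modes with singular Hessian, remain open.

(c) We have not tabulated $\mathbb D$. The explicit cutoff is probably quite conservative.

## 5. Proof sketches and outlines

*Subsection 6.1.* The inequality $\Lambda_n\ge0$ applies only to convex functions. We introduce a functional $\mu_n$ that measures the cost of repairing a failure of convexity. It permits localization and gives $u_n=O_p(1)$. We also show that repairs are cheap near the creases of $F_n$.

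*Subsection 6.2.* We deform the sample by two opposite $P_0$-preserving maps, each a translation near the mode. We pull the two resulting estimators back and average them. The first-order failures of convexity cancel in the average. Hence both pulled-back estimators are close to $F_n$, and every limit is stationary.

*Subsection 6.3.* Two stationary solutions differ by a boundary term, which is negligible per unit area. Hence they coincide.

*Subsection 6.4.* Contiguous deformations of the sample determine the Legendre transform of $\mathcal E_n$. Convex duality then gives the constrained minimum. We never need to characterize the constrained estimator.

*Subsections 6.5 and 6.6* treat the law of $\mathbb D$.

## 6. Proofs

Constants $C,c$ are absolute unless subscripts indicate otherwise. Throughout, $n$ is sufficiently large.

### 6.1. Proofs for local rates of convergence

Let $D_1$ be the Wasserstein-1 distance. Choose $\tau_n\to0$ with $\tau_n/h\to\infty$ and $P\{D_1(\mathbb P_n,P_0)\le\tau_n\}\to1$. Obtain $\mathbb P_n^\circ$ from $\mathbb P_n$ by moving every observation in $B_{\tau_n}$ to $0$, and put
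$$\mathcal G_n=\{D_1(\mathbb P_n^\circ,P_0)\le2\tau_n\}.$$
Then $P(\mathcal G_n)\to1$. This event is unchanged if the $Y_i$ are moved by a diffeomorphism that is the identity outside a fixed disc. All pathwise statements below are made on $\mathcal G_n$.

Fix $r_0>0$ so that $I/2\le D^2q_n\le2I$ and $1/2\le\rho_n\le2$ on $\Omega_n=B_{r_0/h}$, and so that $B_{r_0}$ is interior to the support of $f_0$. By Lemma 7.3, $h^2\sup_{\Omega_n}|u_n|$ is bounded by a nonrandom null sequence. Hence, for $\psi$ supported in $\Omega_n$,
$$\Lambda_n(\psi)=W_n(\psi)+\int\psi a_nu_n,\qquad a_n=\rho_n\frac{1-e^{-h^2u_n}}{h^2u_n}\in[1/4,4].\tag{6.1}$$
Since $e^{-s}-1+s\ge c\min(|s|,s^2)$, we also have
$$\mathcal B_n(G)\ge c\int_{\Omega_n}\min(|G-F_n|,|G-F_n|^2).\tag{6.2}$$

For bounded $\beta\ge0$ supported in $\Omega_n$, define
$$\mu_n(\beta)=\inf\{\Lambda_n(\chi):\chi\text{ continuous on the hull},\ D^2\chi\ge\beta I\}.$$
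This functional is nonnegative, monotone, positively homogeneous and subadditive. By Lemma 2.1A,
$$D^2g\ge-\beta I\quad\Longrightarrow\quad\Lambda_n(g)\ge-\mu_n(\beta).\tag{6.3}$$

We measure the noise by
$$N_n(y,R,s)=\sup\{|W_n(1_A)|:A\subset B(y,R)\text{ compact, convex, of area}\le s\},$$
and write $N_n(y,R)=N_n(y,R,\infty)$. Suppose that $\psi=(G_1-G_2)1_{B(y,R)}$, with $G_i$ convex and $|G_i|\le b$ on the disc. Writing $G_1-G_2=\int_{-b}^b(1_{\{G_2\le t\}}-1_{\{G_1\le t\}})\,dt$ gives
$$|W_n(\psi)|\le4bN_n(y,R).\tag{6.4}$$

In the next two lemmas, $R\ge1$ and $B(y,4R)\subset\Omega_n$.

**Lemma 6.1.** *If $|u_n|\le\varepsilon R^2$ on $B(y,4R)$ with $\varepsilon\le1/2$, then*
$$\mu_n(1_{B(y,2R)})\le CR^2\{\varepsilon R^4+N_n(y,4R)\}.$$

*Proof.* Put $b(x)=(9R^2-|x-y|^2)/8$ and $\psi=(b-u_n)_+1_{B(y,4R)}$. On the disc, $\chi=F_n+\psi$ equals $\max(F_n,q_n+b)$, and $D^2(q_n+b)\ge I/4$.

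We have $b\ge5R^2/8$ on $B(y,2R)$ and $b=-7R^2/8$ on the boundary of $B(y,4R)$. So $\chi$ is convex and equals $q_n+b$ on $B(y,2R)$. The cost is therefore at most $4\Lambda_n(\chi)=4\Lambda_n(\psi)$.

After subtracting the tangent plane of $q_n$ at $y$, both $\chi$ and $F_n$ are bounded by $CR^2$ on the disc. Apply (6.1) and (6.4). ∎

**Lemma 6.2.** *There is an absolute $\varepsilon_0\in(0,1/16]$ with the following property. If $|u_n|\le\varepsilon_0R^2$ on $B(y,4R)$ and $N_n(y,4R)\le\varepsilon_0^4R^4$, then $|u_n|\le\varepsilon_0(R/4)^2$ on $B(y,R)$.*

*Proof.* Write $\varepsilon=\varepsilon_0$. The function $u_n+|\cdot|^2$ is convex. Difference quotients with step $\sqrt\varepsilon R$ therefore give $|\nabla u_n|\le3\sqrt\varepsilon R$ on $B(y,2R)$.

Take a smooth cutoff $0\le\gamma\le1$ at scale $R$, equal to $1$ on $B(y,3R/2)$ and supported in $B(y,2R)$. Put $w=\gamma^6$ and
$$g=F_n-wu_n=(1-w)F_n+wq_n.$$
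Then
$$D^2g\ge\big(\tfrac12\gamma^6-C\gamma^5\sqrt\varepsilon-C\gamma^4\varepsilon\big)I\ge-C\varepsilon^31_{B(y,2R)}I,$$
because the bracket is negative only where $\gamma\le C'\sqrt\varepsilon$.

By (6.3) and Lemma 6.1, $\Lambda_n(wu_n)\le C\varepsilon^4R^6$. By (6.4), $|W_n(wu_n)|\le CR^2N_n(y,4R)$. Thus (6.1) gives $\int wu_n^2\le C\varepsilon^4R^6$.

For $x\in B(y,R)$, apply Lemma 7.1A to $u_n+|\cdot-x|^2$ on $B(x,t)$ with $t=\varepsilon^{2/3}R$. This gives
$$|u_n(x)|\le C(t^{-1}\varepsilon^2R^3+t^2)\le C\varepsilon^{4/3}R^2.$$
Choose $\varepsilon$ small. ∎

**Proposition 6.3.** *For $y\in\Omega_n/2$ there are random variables $Z_y$ whose moments of each order are bounded uniformly in $n$ and $y$, with the following properties.*

*A. We have $|u_n|\le\varepsilon_0R^2$ on $B(y,4R)$ for every power $R$ of $4$ with $Z_y\le R\le r_0/(8h)$.*

*B. We have $|u_n|+|\nabla u_n|\le CZ_y^2$ on $B(y,8)$, and $\mu_n(1_{B(y,8)})\le CZ_y^6$.*

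*Proof.* Let $J$ be the largest integer with $4^J\le r_0/(8h)$. Let $R_y=4^j$, where $j\ge1$ is the least integer such that
$$N_n(y,4^{i+1})\le\varepsilon_0^44^{4i}\quad\text{for all }j<i\le J.$$
The bound in A holds at $R=4^J$ because $h^2u_n\to0$ uniformly. Lemma 6.2 carries it down to $R_y$.

Lemma 7.2A gives $P(R_y=4^j)\le C_p4^{-3jp}$ for every $p$. By the Cauchy–Schwarz inequality, $Z_y=R_y+N_n(y,4R_y)$ has bounded moments. Part B follows from Lemma 6.1 and the gradient bound in the proof of Lemma 6.2, both at $R=R_y\ge4$. ∎

Given $\varepsilon,\eta\in(0,1)$, call $x$ *rough* if $\partial F_n(B(x,\eta))$ has diameter greater than $\varepsilon$.

**Lemma 6.4.** *Let $R$ be a fixed power of $4$. Suppose that $Z_y\le R$ and that $\eta$ is small enough in terms of $R$. Then the rough points of $B(y,1)$ lie in a finite union $S$ of discs with*
$$\mu_n(1_S)\le C_R\varepsilon^{-1}\{\eta/\varepsilon+N_n(y,4R,C_R\eta/\varepsilon)\}.$$

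*Proof.* Let $x\in B(y,1)$ be rough. Choose affine functions $\ell_1,\ell_2$ that support $F_n$ at points $x_1,x_2\in B(x,\eta)$ and whose slopes differ by more than $\varepsilon$. With $\ell=(\ell_1+\ell_2)/2$,
$$F_n-\ell\ge|\ell_1-\ell_2|/2\ \text{ everywhere},\qquad F_n-\ell\le C_R\eta\ \text{ on }B(x,\eta).$$
For $x'$ on the boundary of $B(y,4R)$, Proposition 6.3A gives
$$F_n(x')-\ell_i(x')\ge F_n(x')+F_n(x_i)-2F_n\big(\tfrac{x'+x_i}2\big)\ge R^2/2-4\varepsilon_0R^2\ge R^2/4.$$

Put
$$Q=\ell+C_R\eta+\eta\sqrt{\eta^2+|\cdot-x|^2},\qquad\psi=(Q-F_n)_+1_{B(y,4R)}.$$
For small $\eta$, the function $F_n+\psi$ is convex. On $B(x,\eta)$ it equals $Q$, whose Hessian there is at least $2^{-3/2}I$.

On $B(y,4R)$ we have $0\le Q-\ell\le C_R'\eta$, so
$$\psi=\int_0^{C_R'\eta}\big(1_{\{F_n-\ell\le t\}}-1_{\{F_n-\ell\le t,\ Q-\ell\le t\}}\big)\,dt.$$
Both sets are convex and lie in a strip of width $4C_R'\eta/\varepsilon$. Enlarging $C_R$, we obtain from (6.1)
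$$\mu_n(1_{B(x,\eta)})\le C_R\eta\{\eta/\varepsilon+N_n(y,4R,C_R\eta/\varepsilon)\}.$$

Now take a maximal $\eta$-separated set of rough points in $B(y,1)$. By Lemma 7.1B, the measure $\Delta F_n$ gives mass at least $c\varepsilon\eta$ to the disc of radius $4\eta$ around each of them. These discs have bounded overlap, and $\Delta F_n(B(y,5))\le C_R$. So there are at most $C_R/(\varepsilon\eta)$ points. Sum the last display over them. ∎

### 6.2. Proof of translation invariance

By Proposition 6.3 and Lemma 7.2, $(W_n,u_n)$ is tight. Here $W_n$ is viewed in $\prod_{R\in\mathbb N}C(\mathcal K_R)$, and $u_n$ carries the topology of locally uniform convergence.

**Proposition 6.5.** *Every subsequential limit of $(W_n,u_n)$ has a translation invariant law.*

*Proof.* It suffices to treat a short vector $z$. Choose a smooth divergence-free field $\zeta$, supported in $B_2$, with $\zeta=z$ on $B_1$ and $|\zeta|\le1$. It is obtained as the rotated gradient of a truncated linear function. In this proof all expectations are restricted to $\mathcal G_n$.

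*Step 1: the deformations.* Fix an integer $K$ and $L\ge10$, and put $L_k=8^kL$. Let $\Phi_{n,t}^k$ be the flow of $\zeta(y/L_k)/\rho_n(y)$. It preserves $\rho_n\,dy$. Set
$$\Phi_n^\pm=\Phi^K_{n,\pm1/K}\circ\cdots\circ\Phi^1_{n,\pm1/K}.$$
These maps move points by at most $2$ and are the identity outside $B_{2L_K}$. As $n\to\infty$ they converge in $C^2$ to the maps $\Phi^\pm$ obtained with $\rho_n=1$.

On $B_{4L}$ we have $\Phi^\pm(y)=y\pm z$. Off the annuli $A_k=\{L_k/2\le|y|\le2L_k\}$, the maps $\Phi^\pm$ are locally translations. On $A_k$, the factors before the $k$th act as the identity and the later ones as translations. Hence, on $A_k$,
$$\nabla\Phi^\pm=I\pm\frac{\nabla\zeta(y/L_k)}{KL_k}+O(K^{-2}L_k^{-2}),\qquad D^2\Phi^\pm=\pm\frac{D^2\zeta(y/L_k)}{KL_k^2}+O(L_k^{-3}).\tag{6.5}$$

*Step 2: an identity.* Each sample $(\Phi_n^\pm(Y_i))_i$ has the law of $(Y_i)_i$. We mark the quantities computed from it by $\pm$. The three samples share the event $\mathcal G_n$. On that event they have the same convex hull, since only interior points are moved.

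Define $g^\pm=q_n+u_n^\pm\circ\Phi_n^\pm$, which equals $F_n^\pm$ outside $B_{2L_K}$. Put $\Xi=\mathcal L_n(q_n)-\mathcal L_n(F_n)$. Since $\Phi_n^\pm$ preserves $\rho_n\,dy$,
$$\mathcal L_n(q_n)-\mathcal L_n(g^\pm)=\Xi^\pm,\qquad\text{so that}\qquad\mathcal E_n(g^\pm)=\Xi-\Xi^\pm.$$
The variable $\Xi=n\mathbb P_n(\hat\varphi_n-\varphi_0)$ is integrable on $\mathcal G_n$, by Lemma 7.3. Thus $\mathbb E\mathcal E_n(g^\pm)=0$.

Put $S_n=\mathcal B_n(g^+)+\mathcal B_n(g^-)$ and $\bar g=(g^++g^-)/2$. Lemma 2.1B gives
$$\mathbb ES_n=-2\mathbb E\Lambda_n(\bar g).\tag{6.6}$$

*Step 3: the convexity defect.* Let $p^\pm=(\nabla u_n^\pm)\circ\Phi_n^\pm$. Since $F_n^\pm$ is convex, the chain rule, applied after mollification, gives on $B_{2L_K+3}$
$$D^2g^\pm\ge D^2q_n-(\nabla\Phi_n^\pm)^{\top}(D^2q_n\circ\Phi_n^\pm)\nabla\Phi_n^\pm+p^\pm\cdot D^2\Phi_n^\pm.\tag{6.7}$$
Average the two inequalities and use (6.5). The terms linear in $\nabla\zeta$ cancel. Also $\nabla g^\pm-\nabla q_n=(\nabla\Phi_n^\pm)^\top p^\pm$.

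Write $p^*=1+|p^+|+|p^-|$. We obtain $D^2\bar g\ge-\beta I$, where
$$\beta=o(1)p^*1_{B_{2L_K}}+C\sum_{k=1}^K\frac{1_{A_k}}{L_k^2}\Big\{\frac1{K^2}+\frac{p^*}{L_k}+\frac{|\nabla g^+-\nabla g^-|}K\Big\}.$$
Here $o(1)$ is nonrandom and refers to $n\to\infty$ with $K,L$ fixed.

Cover the plane by the discs $B(y,1)$, $y\in\mathbb Z^2$. Put $\bar Z_y=\max(Z_y,Z_y^+,Z_y^-)$ and
$$c_y=\mu_n\big(|\nabla g^+-\nabla g^-|1_{B(y,1)}\big).$$
Proposition 6.3 gives $p^*\le C\bar Z_y^2$ on $B(y,3)$ and $c_y\le C\bar Z_y^8$. By (6.3) and (6.6),
$$\mathbb ES_n\le\frac CK+\frac CL+C\max_k\operatorname{avg}_k\mathbb Ec_y+o(1),\tag{6.8}$$
where $\operatorname{avg}_k$ averages over the discs that meet $A_k$. In particular, $\limsup_n\mathbb ES_n\le C$.

*Step 4: the third term of (6.8).* Fix $R,\varepsilon,\eta$ as in Lemma 6.4, and consider $y$ with $\bar Z_y\le R$. On $B(y,3)$, the functions $g^\pm-F_n$ are $C_R$-Lipschitz, and (6.7) gives $D^2g^\pm\ge-C_RI$.

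Call $y$ *exceptional* if $|g^\pm-F_n|>\eta^2$ somewhere on $B(y,2)$, for either sign. By (6.2) and the Lipschitz bound, there are at most $C_{R,\eta}S_n$ exceptional $y$. For them we use $c_y\le C_R$.

Let $y$ be nonexceptional, let $x\in B(y,1)$ be nonrough, and let $p\in\partial F_n(x)$. If $g^\pm$ is differentiable at $x$, then for every unit vector $e$,
$$\eta\nabla g^\pm(x)\cdot e-C_R\eta^2\le g^\pm(x+\eta e)-g^\pm(x)\le\eta(p\cdot e+\varepsilon)+2\eta^2.$$
Therefore $|\nabla g^+-\nabla g^-|\le2\varepsilon+C_R\eta+C_R1_S$ almost everywhere on $B(y,1)$.

Lemmas 6.4 and 7.2B now give
$$\limsup_n\operatorname{avg}_k\mathbb Ec_y\le\sup_{n,y}C\mathbb E[\bar Z_y^8;\bar Z_y>R]+C_R\Big\{\varepsilon+\frac\eta{\varepsilon^2}+\frac{\eta^{1/4}}{\varepsilon^{5/4}}\Big\}+\frac{C_{R,\eta}}{L^2}.$$
Choose $R$ large, then $\varepsilon$ small, then $\eta$ small, and then $L$ large. Together with (6.8), this shows that $\limsup_n\mathbb ES_n$ can be made arbitrarily small by taking $K$ and $L$ large.

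*Step 5: conclusion.* Let $\psi$ be smooth and supported in $B_L$. Then
$$W_n^+(\psi)=W_n(\psi\circ\Phi_n^+)=W_n(\psi(\cdot+z))+o_p(1).$$
Since $u_n^+\circ\Phi_n^+-u_n=g^+-F_n$, (6.2) gives
$$|\langle u_n^+,\psi\rangle-\langle u_n,\psi(\cdot+z)\rangle|\le C_\psi(S_n+S_n^{1/2})+o_p(1).$$
The pair $(W_n^+,u_n^+)$ has the law of $(W_n,u_n)$. Apply these relations to finitely many $\psi$, let $n\to\infty$, and use Step 4. ∎

### 6.3. Proof of Theorem 3.1A

Whenever countably many statistics converge jointly in distribution, we realize the samples so that they converge almost surely (van der Vaart and Wellner, 1996, Theorem 1.10.4). We include the indicators of $\mathcal G_n$ and, when needed, the $Z_y$. Then $W_n(\psi_n)\to W(\psi)$ whenever $\psi_n\to\psi$ uniformly and $(\psi_n)$ is bounded in $\mathcal T$.

*Existence.* Let $(W,U)$ be a subsequential limit of $(W_n,u_n)$. Properties (i), (iii) and (iv) follow from Propositions 6.3 and 6.5.

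For (ii), let $G=F+\psi$ be convex, with $\psi$ supported in $B_R$. Put $\delta_n=n^{-1}+\sup_{B_{R+3}}|F_n-F|$. Take a smooth $\vartheta$ equal to $1$ on $B_{R+1}$ and to $-1$ outside $B_{R+2}$. Define
$$G_n=\begin{cases}G+2\delta_n&\text{on }B_{R+1},\\ \max(F+2\delta_n\vartheta,F_n)&\text{on }B_{R+3}\setminus B_R,\\ F_n&\text{outside }B_{R+2}.\end{cases}$$
The definitions agree on the overlaps, and $D^2G_n\ge-C\delta_n1_{B_{R+3}}I$. By (6.3) and Proposition 6.3B, $\liminf\Lambda_n(G_n-F_n)\ge0$. The functions $G_n-F_n$ are bounded in $\mathcal T$ and converge uniformly to $\psi$. So (6.1) gives $\Lambda(\psi)\ge0$.

*Uniqueness.* Couple two stationary solutions $U_1,U_2$ so that they share $W$ and are conditionally independent given $W$. The triple is stationary. Put $v=U_2-U_1$ and $w=\gamma(\cdot/L)$, where $0\le\gamma\le1$ is smooth, equals $1$ on $B_1$, and vanishes outside $B_2$. Then, for $L\ge1$,
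$$D^2(q+U_1+wv)\ge-CL^{-1}(|v|+|\nabla v|)1_{B_{2L}}I.$$

For $y\in\mathbb Z^2$, let $R$ be the least positive integer with $|U_1|\le R^2/2$ on $B(y,4R)$. By (iii), (iv) and a union bound, $R$ has all moments. Construct $\psi_y$ from $U_1$ and this $R$ as in Lemma 6.1. Then $q+U_1+\psi_y$ is convex, with Hessian at least $I/4$ on $B(y,1)$.

A translate of $\psi_y/(CR)$ lies in $\mathcal K_{4R}$. For fixed $r$, $\sup_{\mathcal K_r}|W|$ is distributed as $r^2\sup_{\mathcal K_1}|W|$. Hence $\Lambda_1(\psi_y)$ has all moments.

Let $b_y=4CL^{-1}\sup_{B(y,1)}(|v|+|\nabla v|)$ for $|y|\le2L+1$. The function
$$q+U_1+\frac{wv+\sum_yb_y\psi_y}{1+\sum_yb_y}$$
is convex, so (ii) gives $\Lambda_1(wv)\ge-\sum_yb_y\Lambda_1(\psi_y)$. The absolute value of the right side has expectation $O(L)$. The same argument applies to $\Lambda_2(-wv)$.

Since $\Lambda_1(wv)+\Lambda_2(-wv)=-\int wv^2$, stationarity gives $L^2\mathbb Ev(0)^2=O(L)$. Thus $v=0$. Applying this to two copies of one solution shows that $U$ is a function of $W$. ∎

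We have also proved that $(W_n,u_n)\to_d(W,\mathcal U(W))$ along the full sequence.

### 6.4. Proofs of Theorem 3.1B and Theorem 3.2A and B

*Step 1: contiguous samples.* Write each $\theta\in\Theta$ as $-\operatorname{div}V$, with $V$ smooth and compactly supported, and with $V=0$ for $\theta=0$. Replace $Y_i$ by $Y_i+h^2V(Y_i)$, and mark the resulting quantities by the subscript $\theta$.

The new points have density proportional to $\rho_n+h^2\theta_n$. Here the $\theta_n$ have integral zero and a common compact support, and converge uniformly to $\theta$. The log-likelihood ratio of the new law to the old one is therefore $W_n(\theta)-\|\theta\|^2/2+o_p(1)$. Also,
$$W_{n,\theta}(\psi)=W_n\big(\psi\circ(\mathrm{id}+h^2V)\big)+\langle\theta_n,\psi\rangle=W_n(\psi)+\langle\theta,\psi\rangle+o_p(1),$$
uniformly on each $\mathcal K_R$, by Lemmas 7.1C and 7.2C.

Le Cam's third lemma and the Cameron–Martin formula give the following implication for any statistic $T_n$:
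$$(W_n,T_n)\to_d(W,T(W))\quad\Longrightarrow\quad(W_n,T_{n,\theta})\to_d(W,T(W+\theta)).\tag{6.9}$$
All these limits are functions of $W$, so the convergence is joint in $\theta\in\Theta$. We may thus assume that, almost surely, $W_{n,\theta}\to W+\theta$ and $F_{n,\theta}\to F_\theta$ for every $\theta\in\Theta$.

If convex functions $G_n$ converge locally uniformly to a finite $G$, then
$$\mathcal L_{n,\theta}(G_n)-\mathcal L_n(G_n)\to\langle\theta,G\rangle.\tag{6.10}$$
Indeed, the left side is $(W_{n,\theta}-W_n)(wG_n)$ for a smooth cutoff $w$ equal to $1$ on a disc containing the support of $V$.

*Step 2: the Legendre transform.* Put $M_n(\theta)=\min\mathcal L_{n,\theta}-\min\mathcal L_n-\langle\theta,F\rangle$. Evaluate $\mathcal L_{n,\theta'}$ at $F_{n,\theta}$, and use (6.10), Lemma 2.1 and Fatou's lemma. The sequences $M_n(\theta)$ are bounded, and every subsequential limit $M$ satisfies $M(0)=0$ and
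$$M(\theta')+\tfrac12\|F_{\theta'}-F_\theta\|^2\le M(\theta)+\langle\theta'-\theta,F_\theta-F\rangle.\tag{6.11}$$
Apply this in both directions to the consecutive points $j\theta/k$. The resulting upper and lower Riemann sums for $M(\theta)$ differ by $k^{-1}|\langle\theta,F_\theta-F\rangle|$. So $M$ is the function in Theorem 3.1B, and $M_n\to M$.

Adding (6.11) to the same inequality with $\theta,\theta'$ exchanged gives $\|F_\theta-F_{\theta'}\|\le\|\theta-\theta'\|$. Hence $M$ extends to a concave function on $L^2$, with 1-Lipschitz gradient $F_\theta-F$, and
$$-\tfrac12\|\theta\|^2\le M(\theta)\le0.$$
By convex duality, $\mathcal E(G)\ge\frac12\|G-F\|^2$, and $\mathcal E$ is strictly convex where finite. Moreover,
$$\mathcal E(F_\theta)=M(\theta)-\langle\theta,F_\theta-F\rangle\le\tfrac12\|\theta\|^2.\tag{6.12}$$
For $\theta\in\Theta$, (6.10) shows that $\mathcal E_n(F_{n,\theta})\to\mathcal E(F_\theta)$.

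*Step 3: compactness and the lower bound.* Let $G_n$ be convex with $\mathcal E_n(G_n)$ bounded. By (6.2) and Lemma 7.1A, a subsequence converges locally uniformly to a finite convex $G$. Fatou's lemma gives $G-F\in L^2$. Since $\mathcal L_{n,\theta}(G_n)\ge\min\mathcal L_{n,\theta}$, (6.10) gives, along this subsequence,
$$\liminf\mathcal E_n(G_n)\ge\mathcal E(G).\tag{6.13}$$

The sublevel sets of any convex $G$ with $G-F\in L^2$ are bounded. Otherwise $G$ would be bounded above on discs $B(x_k/2,1/2)$ with $|x_k|\to\infty$. This is impossible, since (iii) and (iv) imply $F(y)\sim|y|^2/2$ at infinity. By convexity, the sets $\{G_n\le G_n(0)\}$ are then uniformly bounded along the subsequence.

*Step 4: imposing the constraint.* With $G_n\to G$ as above, put $\psi_n=(G_n(0)-G_n)_+$ and $\psi=(G(0)-G)_+$. The function $G_n+\psi_n$ is convex and is minimized at $0$. The $\psi_n$ are bounded in $\mathcal T$. Expanding the exponential in $\mathcal L_n$ gives
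$$\mathcal E_n(G_n+\psi_n)-\mathcal E_n(G_n)\to\kappa(G):=W(\psi)+\int\psi\,(G-q+\psi/2).$$
The functional $\kappa$ vanishes on $\mathcal M$. It is continuous along convex functions converging in $F+L^2$, since these converge locally uniformly. Taking $G_n=F_{n,\theta}$ gives
$$\limsup\log\lambda_n(0)\le\inf_{\theta\in\Theta}\{\mathcal E(F_\theta)+\kappa(F_\theta)\}<\infty.\tag{6.14}$$

*Step 5: the upper bound.* Let $G\in\mathcal M$ have $\mathcal E(G)<\infty$. Let $\theta^{(k)}\in L^2$ maximize
$$M(\theta)-\langle\theta,G-F\rangle-\|\theta\|^2/(2k).$$
Comparison with $\theta=0$ gives $\|\theta^{(k)}\|^2\le2k\mathcal E(G)$. The first-order condition gives
$$F_{\theta^{(k)}}-G=\theta^{(k)}/k\to0\quad\text{in }L^2.$$
By (6.12),
$$\mathcal E(F_{\theta^{(k)}})=M(\theta^{(k)})-\langle\theta^{(k)},G-F\rangle-\|\theta^{(k)}\|^2/k\le\mathcal E(G).$$
Both terms in the infimum (6.14) are continuous in $\theta\in L^2$, and $\kappa(F_{\theta^{(k)}})\to0$. So that infimum is at most $\inf_{\mathcal M}\mathcal E$.

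Now apply Step 3 to constrained near-minimizers $G_n$. Every limit point lies in $\mathcal M$ and, by (6.13), minimizes $\mathcal E$ there. Strict convexity makes the minimizer $F^0$ unique. Thus
$$\log\lambda_n(0)\to\mathcal E(F^0),\qquad F_n^0\to F^0.$$
The value $\mathcal E(F^0)$ equals the countable infimum in (6.14), and $F^0$ is the limit of $\max(F_\theta,F_\theta(0))$ along a minimizing sequence. Both are therefore measurable functions of $W$. ∎

### 6.5. Proof of Theorem 3.2C

*Size of the region.* Suppose that $x_n\in J_{n,\alpha}$. Choose $G_n$ minimized at $x_n/h$ with $\mathcal E_n(G_n)\le d_\alpha/2+1$. By Step 3 above, $x_n/h$ is bounded almost surely. This proves the size bound. The coverage statement follows once we show that $\mathbb D$ has no atoms.

*No positive atoms.* Suppose that $P(\mathbb D=c)>0$ for some $c>0$. On this event $F^0\ne F$. So there are $\theta\in\Theta$ and a set $A$ of values of $W$, of positive probability, on which
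$$\mathbb D=c\quad\text{and}\quad\langle\theta,F^0-F\rangle\le-1.$$
For rational $t>0$, use a constrained near-minimizer of $\mathcal L_n$ as a competitor for the sample deformed by $t\theta$. By (6.9) and (6.10), almost surely on $A$,
$$\tfrac12\mathbb D(W+t\theta)\le\tfrac c2+t\langle\theta,F^0-F\rangle-M(t\theta)\le\tfrac c2-t+\tfrac12t^2\|\theta\|^2.$$
Thus $P(W\in A,\ W+t\theta\in A)=0$ for all small rational $t>0$. But Cameron–Martin translations are continuous in probability, so this probability tends to $P(W\in A)$. This is a contradiction.

*No atom at zero.* If $\mathbb D=0$, then $F^0=F$, so $0\in\partial F(0)$. By stationarity, $U$ is almost surely differentiable at $0$, and then $\nabla U(0)=0$.

By Alexandrov's theorem and the Lebesgue density theorem, the Hessian of $U$ exists and vanishes at almost every point of $\{\nabla U=0\}$. By stationarity and Fubini's theorem, almost surely on $\{\mathbb D=0\}$,
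$$U(y)-U(0)=o(|y|^2)\quad\text{as }y\to0.$$

Fix a smooth nonzero $\psi$ supported in $B_1$ with $-I/2\le D^2\psi\le I/2$, and fix $\varepsilon<1/4$. Put
$$\psi_r=r^2\psi(\cdot/r),\qquad\chi_r=\big\{\varepsilon(4r^2-|y|^2)+U(0)-U\big\}_+1_{B_{3r}}.$$
For small $r$ we have $|U-U(0)|\le\varepsilon r^2$ on $B_{3r}$. Then $F+\chi_r$ is convex, with Hessian $(1-2\varepsilon)I$ on $B_r$. So $F+\chi_r\pm\psi_r$ is convex, and (ii) gives
$$|W(\psi_r)|\le|W(\chi_r)|+O(r^4).$$

The functions $r^{-2}\chi_r(r\,\cdot)$ lie in a fixed bounded subset of $\mathcal T$ and have uniform norm at most $5\varepsilon$. Let $\omega(\varepsilon)$ be the supremum of $|W|$ over all such functions. The rescaled process $g\mapsto r^{-1}W(g(\cdot/r))$ is again white noise. Dividing by $r^3$ and letting $r\to0$ gives
$$P(\mathbb D=0)\le P\{|W(\psi)|\le\omega(\varepsilon)+\varepsilon\}.$$
The right side tends to zero with $\varepsilon$, by continuity of $W$. ∎

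### 6.6. Proof of Theorem 3.3

It suffices to treat $\phi(x)=(x-s)_+$.

*Part A.* Let $\mathcal P$ be the set of pairs $(g,p)\in\mathbb R^n\times\mathbb R^d$ such that some convex function has values $g$ on the design and subgradient $p$ at $m$. This is a polyhedral cone. For $\varepsilon>0$, put
$$Q_Y(g,p)=\tfrac12|Y-g|^2+\tfrac\varepsilon2|p|^2.$$
Its minimizer $(\hat g,\hat p)$ over $\mathcal P$ is continuous in $Y$. The function
$$\Delta(p)=\min_{g:(g,p)\in\mathcal P}Q_Y(g,p)-\min_{\mathcal P}Q_Y$$
is finite and convex.

Suppose that a data vector $Y'$ has minimizer $(\hat g',p)$. Strong convexity of $Q_{Y'}$ gives
$$\Delta(p)\le Q_Y(\hat g',p)-Q_Y(\hat g,\hat p)\le(Y'-Y)\cdot(\hat g'-\hat g)-\tfrac12|\hat g'-\hat g|^2\le\tfrac12|Y'-Y|^2.$$
So $2\Delta(p)$ is at most the squared distance from $Y$ to the fiber $\{\hat p=p\}$.

Apply Lemma 7.4, adding dummy Gaussian coordinates if $n<d$. There is a nonrandom $p$ for which $2\Delta(p)$ is stochastically at most $\chi^2_d$. By symmetry, $\Delta(-p)$ has the same law as $\Delta(p)$. Convexity gives
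$$\mathbb E\phi(2\Delta(0))\le\mathbb E\phi(\chi_d^2).$$
Finally, $2\Delta(0)\to T$ as $\varepsilon\to0$. Apply Fatou's lemma.

*Part B.* Let $k_r$ be a smooth even probability density supported in $B_r$, and put $T_rG=\int k_r\nabla G$. For $\lambda\in\mathbb R^2$ let $\theta_\lambda=-\lambda\cdot\nabla k_r$, so that $\langle\theta_\lambda,G\rangle=\lambda\cdot T_rG$. Define
$$\Delta_{r,A}(p)=\max_{|\lambda|\le A}\{M(\theta_\lambda)+\lambda\cdot(T_rF-p)\}.$$
This is convex and $A$-Lipschitz in $p$. It differs from $A|T_rF-p|$ by at most a constant $C_{r,A}$.

By uniqueness in Theorem 3.1A, $\mathcal U$ commutes with the reflection $y\mapsto-y$. Hence $\Gamma(p)=\mathbb E\phi(2\Delta_{r,A}(p))$ is even and convex, and is minimized at $0$. By the definition of $\mathcal E$ and (6.12),
$$T_rF_\theta=p\quad\Longrightarrow\quad2\Delta_{r,A}(p)\le\|\theta\|^2.\tag{6.15}$$

Let $V_N$ be the real span of the first $N$ elements of $\Theta$. Write $W=W'+\xi$, where $\xi$ is standard Gaussian in $V_N$ and independent of $W'$. For almost every $W'$, the map
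$$\xi\mapsto T_r(q+\mathcal U(W'+\xi))$$
has a Lipschitz version, because $\|F_\theta-F\|\le\|\theta\|$ almost surely for a dense set of $\theta\in V_N$. For almost every $\xi$, the value of this version at $\xi+\theta$ is $T_rF_\theta$ for all $\theta\in V_N$. Lemma 7.4 and (6.15) give, for large $N$,
$$\min_p\mathbb E\big[\phi(2\Delta_{r,A}(p))\mid W'\big]\le\mathbb E\phi(\chi_2^2).$$

As $N\to\infty$, the conditioning $\sigma$-fields decrease to a trivial one. The conditional expectations are uniformly Lipschitz and uniformly coercive in $p$. By reverse martingale convergence, their minima converge to $\Gamma(0)$. Letting $A\to\infty$, we obtain
$$\mathbb E\phi(2\Delta_r)\le\mathbb E\phi(\chi_2^2),\qquad\Delta_r:=\sup_\lambda\{M(\theta_\lambda)+\lambda\cdot T_rF\}.$$

Now penalize this supremum by $|\lambda|^2/(2j)$, as in Step 5 of Subsection 6.4. At the maximizer,
$$T_rF_{\theta_\lambda}=\lambda/j,\qquad|\lambda|^2\le2j\Delta_r,\qquad\mathcal E(F_{\theta_\lambda})\le\Delta_r.$$
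So there is a convex $G_r$ with $|T_rG_r|\le r$ and $\mathcal E(G_r)\le\Delta_r$.

Along any sequence $r\to0$ on which $\Delta_r$ is bounded, a subsequence of $G_r$ converges locally uniformly to some $G$ with $G-F\in L^2$. The vector $T_rG_r$ is an average of gradients near $0$, so $0\in\partial G(0)$. Thus $G\in\mathcal M$. Lower semicontinuity of $\mathcal E$ gives $\mathbb D\le2\liminf_{j}\Delta_{1/j}$, and Fatou's lemma proves the inequality in B.

Finally, for $t\ge2$,
$$P(\mathbb D>t)\le\tfrac12\mathbb E(\chi_2^2-t+2)_+=e^{1-t/2}.$$
This gives the bound on $d_\alpha$. ∎

## 7. Technical lemmas

**Lemma 7.1.** *Let $G$ be convex and finite near the discs mentioned.*

*A. We have $\sup_{B(x,t/2)}(|G|+t|\nabla G|)\le Ct^{-2}\int_{B(x,t)}|G|$.*

*B. The diameter of $\partial G(B(x,\eta))$ is at most $C\eta^{-1}\Delta G(B(x,4\eta))$.*

*C. Consider functions that vanish outside $B_R$ and that, on a fixed larger disc, are differences of uniformly Lipschitz convex functions. They form a bounded set in $\mathcal T$. Boundedness in $\mathcal T$ is preserved by multiplication by smooth functions, and by composition with diffeomorphisms that are bounded in $C^2$ and equal the identity outside a fixed disc.*

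*Proof.* Part A is standard; see Evans and Gariepy (2015, Section 6.3).

For B, subtract a supporting plane at $x$, so that $G\ge G(x)=0$. The circular mean $\bar G(r)$ is convex in $r$. Hence
$$\bar G(r)\le r\bar G'(r+)=\Delta G(B(x,r))/(2\pi).$$
Now apply A with $t=4\eta$.

For C, take the maximum of each convex part with a common steep cone that exceeds both near the boundary of the larger disc and lies below both on $B_R$. This extends the two parts to the plane. Multiplication and composition lower the Hessians by at most a constant, which is corrected by adding a common quadratic. ∎

**Lemma 7.2.**

*A. If $R\ge1$ and $B(y,R)\subset\Omega_n$, then $\{\mathbb EN_n(y,R)^p\}^{1/p}\le C_pR$ for $p\ge2$.*

*B. For fixed $y,R,s$, we have $\limsup_n\mathbb EN_n(y,R,s)\le C_Rs^{1/4}$.*

*C. For each $R$, $W_n\to_dW$ in $C(\mathcal K_R)$. In particular, $W_n$ is asymptotically equicontinuous there.*

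*Proof.* All references are to van der Vaart and Wellner (1996). The process $W_n(\psi)$ is the usual empirical process evaluated at $\sqrt n\,h^2\psi(\cdot/h)$. This function has second moment $\int\psi^2\rho_n$.

Compact convex subsets of a planar disc have $L^2$ bracketing entropy $O(1/\varepsilon)$, relative to the envelope (Corollary 2.7.9). The class $\mathcal K_R$ has entropy $O(1/\varepsilon)$ in the uniform norm (Corollary 2.7.10).

Theorems 2.14.2 and 2.14.5 bound the quantity in A by $C_p\{R+h^2(h^{-4}R^2)^{1/p}\}\le C_p'R$. Lemma 3.4.2 gives B, since the entropy integral up to $\sqrt s$ is $O(s^{1/4})$. Theorem 2.11.23 gives C. ∎

**Lemma 7.3** (Dümbgen, Samworth and Schuhmacher, 2011, Theorem 2.15). *Suppose that $D_1(Q_n,P_0)\to0$. Then, for large $n$, $\int\log f\,dQ_n$ has a unique maximizer $f_n\in\mathcal{LC}$. The maximal values converge to $\int\varphi_0\,dP_0$, and $f_n\to f_0$ uniformly on compact subsets of the interior of the support.*

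**Lemma 7.4** (Gromov, 2003; see also Klartag, 2017). *Let $\xi$ be standard Gaussian in $\mathbb R^N$, and let $g:\mathbb R^N\to\mathbb R^k$ be continuous, with $k\le N$. Then there is $p\in\mathbb R^k$ such that, for all $t>0$,*
$$P\{\operatorname{dist}(\xi,g^{-1}(p))\le t\}\ge P(\chi_k^2\le t^2).$$
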